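# Hyperbolic Coxeter polytopes of finite volume have dimension at most 29

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is no Coxeter polytope of finite volume in $\mathbb H^n$ for $n\ge 30$. This extends Vinberg's theorem on compact and on arithmetic polytopes to all polytopes of finite volume. The best previous bound was $n\le57$. The proof uses neither Coxeter diagrams nor face counts. It compares a spectral upper bound for the density of the mirrors with an isoperimetric lower bound.

## 1. Introduction

The basic open question about hyperbolic Coxeter polytopes is in which dimensions they exist. It lies behind classification results such as that of Ma and Zheng [MZ]. Examples of finite volume are known for $n\le19$ (Vinberg and Kaplinskaya) and for $n=21$ (Borcherds [B]).

Vinberg [V] proved that $n\le29$ if the polytope is compact or its reflection group is arithmetic. In the noncompact arithmetic case, Esselmann [E] obtained the sharp bound $21$. In the compact case, Kolpakov [K] recently obtained $17$. For arbitrary polytopes of finite volume the known bounds are much weaker:

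- $n\le995$, by Prokhorov [P] and Khovanskii [Kh] (1986);
- $n\le81$, by Guo and Zheng [GZ] (2026);
- $n\le57$, by Kolpakov [K] (2026).

All three use Nikulin's method of averaging face numbers, together with weights on Coxeter diagrams. We prove the following by a different method.

**Theorem 1.** *If $\mathbb H^n$ contains a Coxeter polytope of finite volume, then $n\le29$. Equivalently, for $n\ge30$ no lattice in $\operatorname{Isom}(\mathbb H^n)$ is generated by reflections.*

We prove a more general statement. We use the hyperboloid model $\mathbb H^n\subset\mathbb R^{n,1}$.

**Theorem 2.** *Let $\Gamma$ be a lattice in $\operatorname{Isom}(\mathbb H^n)$, let $W$ be the subgroup generated by its reflections, and let $P$ be a chamber of $W$. Suppose that the stabilizer of $P$ in $\Gamma$ fixes a nonzero vector $\xi$ in the closure of the cone over $P$. Then $n\le29$.*

Theorem 1 is the case $\Gamma=W$, with $\xi$ any point of $P$. The hypothesis of Theorem 2 also holds for the automorphism group of $\mathrm{II}_{25,1}$, with $\xi$ Conway's isotropic Weyl vector [C]. So $29$ cannot be replaced in Theorem 2 by a number below $25$. We do not determine the optimal bound in either theorem, and we do not improve the compact bound.

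**Idea of the proof.** We consider all the mirrors of $W$, not only the walls of $P$. Their pair correlation is positive definite. It also has a gap: angles strictly between $\pi/3$ and $\pi/2$ occur only together with much smaller angles. These two facts bound the density of the mirrors from above. This step is modelled on the linear programming bounds for spherical codes and sphere packings [DGS, CE, CZ]. The vector $\xi$ gives a lower bound for the same density, and the two bounds are incompatible for $n\ge30$.

The only computation concerns one explicit polynomial with rational coefficients (Section 5). From now on we assume the hypothesis of Theorem 2 with $n\ge30$, and derive a contradiction.

## 2. The spectral measure of the mirrors

Let $\mathcal H$ be the set of mirrors of reflections in $\Gamma$. It is locally finite. It is nonempty because a lattice fixes no nonzero vector. Choose a torsion-free normal subgroup $\Gamma_0$ of finite index in $\Gamma$, and put
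$$M=\mathbb H^n/\Gamma_0,\qquad \Sigma=\bigsqcup_{H\in\mathcal H/\Gamma_0}H/\operatorname{Stab}_{\Gamma_0}(H).$$

Place a cusp, if there is one, at $\infty$ in the upper half-space. A sufficiently high horoball is moved off itself by every element of $\Gamma$ that does not fix $\infty$. Hence the hemispherical mirrors have bounded radii. The vertical mirrors form finitely many families of equally spaced parallel hyperplanes. It follows that $\Sigma$ has finite area. The *mirror density* is
$$\mu=\operatorname{area}(\Sigma)/\operatorname{vol}(M)>0 .$$

Write $\mathbb E_M$ and $\mathbb E_\Sigma$ for averages over $M$ and $\Sigma$. Let $r_H(x)$ be the distance from $x$ to $H$, and $y_H(x)$ the nearest point of $H$. For a nonnegative function $G$ on $\Sigma\times[0,\infty)$, unfolding gives
$$\mathbb E_M\sum_{H\in\mathcal H}G(y_H,r_H)=\mu\,\mathbb E_\Sigma\int_{\mathbb R}G(y,|r|)\cosh^{n-1}r\,dr. \tag{1}$$

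For a polynomial $p$, define
$$\Phi_p(x)=\sum_{H\in\mathcal H}z_H^{\,n/2}\,p(z_H),\qquad z_H=\cosh^{-2}r_H(x).$$
With $(a)_j=a(a+1)\cdots(a+j-1)$, put
$$N_j=\int_{\mathbb R}\frac{dr}{\cosh^{2j+1}r}=\pi\frac{(1/2)_j}{j!},\qquad K_i=(2i-1)(2i+n-2),\qquad \Pi_j(\lambda)=\prod_{i=1}^j\Big(1+\frac{\lambda}{K_i}\Big).$$
The infinite product $\Pi_\infty$ converges. Let $p\mapsto\widehat p$ be the linear map that sends $z^j$ to $N_j\Pi_j(\lambda)$. It depends on $n$, but the number $\widehat p(0)$ does not. Directly from the definitions,
$$(2j+2)z^{j+1}-(2j+1)z^j\ \longmapsto\ \frac{\lambda}{n+2j}\,N_j\Pi_j(\lambda). \tag{2}$$

**Lemma 1.** *There is a positive measure $\sigma$ on $[0,\infty)$ with $\sigma(\{0\})=\mu$ such that*
$$\mathbb E_\Sigma\Phi_p=\int\widehat p\,d\sigma \tag{3}$$
*for every polynomial $p$. Moreover, the functions $u_j=\Phi_{z^j}/N_j$ satisfy*
$$\mathbb E_M|\nabla u_{60}|^2\le\mu\int\lambda\,\Pi_{27}(\lambda)\,d\sigma. \tag{4}$$

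*Proof.* By (1), $\mathbb E_Mu_j=\mu$. Over a distance $\ell$, each summand of $u_j$ changes by a factor of at most $e^{(n+2j)\ell}$. Each derivative of a summand is bounded by a constant times that summand. So the series converges locally uniformly with all its derivatives.

Next we show that $u_j=O(t)$ at a point $(v,t)$ of large height $t$ in a cusp. It suffices to treat $u_0$. Each family of vertical mirrors contributes $O(t)$. A hemisphere with centre $c$ and radius $\varrho$ has
$$\sinh r_H=\frac{|v-c|^2+t^2-\varrho^2}{2\varrho t}.$$
Its orbit under the translation lattice of the cusp therefore contributes $O(\varrho^n/t)$. The sum of $\varrho^n$ over these orbits is finite, because the series converges at one point. This proves the claim. In particular, $u_j\in L^2(M)$ and $u_j$ is integrable on $\Sigma$.

Let $L=-\Delta\ge0$. On functions of $r_H$ we have $\Delta=\partial_r^2+(n-1)\tanh r\,\partial_r$, and a direct calculation gives
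$$u_{j+1}=(1+L/K_{j+1})\,u_j .$$
Since $M$ is complete, $L$ is essentially self-adjoint. Hence all $u_j$ lie in its domain, and $u_j=\Pi_j(L)u_0$.

Let $\rho$ be the spectral measure of $u_0$ for the normalized volume on $M$. Then $\rho(\{0\})=\mu^2$ and
$$\mathbb E_M(u_ju_k)=\int\Pi_j\Pi_k\,d\rho .$$
Let $k\to\infty$ and unfold the sum defining $u_k$. The probability measures $N_k^{-1}\cosh^{-2k-1}r\,dr$ concentrate at $0$, and their exponential moments tend to $1$. By the bound on the variation of $u_j$, the left side tends to $\mu\,\mathbb E_\Sigma u_j$. The right side tends to $\int\Pi_j\Pi_\infty\,d\rho$ by monotone convergence. So (3) holds with $d\sigma=\mu^{-1}\Pi_\infty\,d\rho$, and $\sigma(\{0\})=\mu$.

We have $\mathbb E_M|\nabla u_{60}|^2=\int\lambda\,\Pi_{60}^2\,d\rho$. So (4) follows once we show $\Pi_{60}/\Pi_{27}\le\Pi_\infty/\Pi_{60}$ on $[0,\infty)$. Since $K\log(1+\lambda/K)$ increases with $K$, it is enough to show
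$$\sum_{i=28}^{60}K_i^{-1}\le\sum_{i\ge61}K_i^{-1}.$$
Put $\nu=(n-1)/2$. Then $K_i^{-1}$ is the value of the decreasing convex function $1/(4x(x+\nu))$ at $x=i-\frac12$. The left sum is at most its integral over $[27,60]$, and the right sum is at least its integral over $[60.5,\infty)$. So it suffices that
$$(1+\nu/60)(1+\nu/60.5)\ge1+\nu/27,$$
which holds for $\nu\ge14$. ∎

## 3. The gap in the angles

For a polynomial $p$ and $T\ge0$, put
$$h_n(T)=\int_0^1p(z)\,(1-z)^{-1/2}\,(1-Tz)_+^{(n-3)/2}\,dz .$$

**Lemma 2.** *Suppose that for all $T\geq 0$,*
$$h_n(T)\le C(T)\,(1-T)_+^{(n-3)/2},\qquad 
C(T)=\begin{cases}151,&T<1/4,\\0,&1/4\le T<1/2,\\-2700,&T\ge1/2.\end{cases} \tag{5}$$
*Then $\mathbb E_\Sigma\Phi_p\le p(1)$.*

*Proof.* At a point of a mirror $H$, the term of $\Phi_p$ indexed by $H$ equals $p(1)$. We show that the other mirrors $H'$ make a nonpositive total contribution to the average. The sum is dominated by a multiple of $u_0$, so we may regroup it and unfold.

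Put $s=\sinh r_{H'}$, and write the summand as $g(s)=z^{n/2}p(z)$ with $z=1/(1+s^2)$. A change of variable gives
$$\int_{\mathbb R}g(s)\,(1+s^2-T)_+^{(n-3)/2}\,ds=h_n(T). \tag{6}$$

*Disjoint mirrors.* Let $e,e'$ be unit normals of $H,H'$, and suppose $T=\langle e,e'\rangle^2\ge1$. The $\Gamma_0$-orbit of the pair $(H,H')$ contributes the integral of $g(s)$ over $H$ modulo the stabilizer of the pair.

If $T>1$, then $s=\sqrt{T-1}\cosh\ell$, where $\ell$ is the distance in $H$ from the foot of the common perpendicular. The volume element is proportional to $\sinh^{n-2}\ell\,d\ell$. If $T=1$, then $s=e^\ell$ for a Busemann function $\ell$ on $H$, and the volume element is proportional to $e^{(n-2)\ell}d\ell$.

In both cases the volume element is proportional to $(1+s^2-T)^{(n-3)/2}ds$. So the contribution is a positive multiple of $h_n(T)$, which is nonpositive by (5).

*Intersecting mirrors.* Group these by the subspace $E=H\cap H'$. Suppose $m\ge2$ mirrors contain $E$. Those other than $H$ make angles $\theta_k=k\pi/m$ with $H$, for $1\le k<m$. At signed distance $\ell$ from $E$ in $H$ we have $s=\sin\theta_k\,|\sinh\ell|$, and the volume element is proportional to $\cosh^{n-2}\ell\,d\ell$. By (6), the orbit of $(H,E)$ contributes a positive multiple of
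$$\sum_{k=1}^{m-1}\frac{h_n(\cos^2\theta_k)}{\sin^{n-2}\theta_k}\le\sum_{k=1}^{m-1}\frac{C(\cos^2\theta_k)}{\sin\theta_k}. \tag{7}$$

For $m=3$ the right side is $0$. For $m\ge4$, exactly $2\lfloor m/4\rfloor$ angles have $\cos^2\theta_k\ge1/2$. This is at least a third of all the angles, and each of them contributes at most $-2700$. Every other angle contributes at most $151\cdot2/\sqrt3<175$. So the sum is negative.

For $m=2$ the left side of (7) is $h_n(0)$. Here we need, and include as part of hypothesis (5), the endpoint condition
$$h_n(0)\le0. \tag{5$'$}$$
Under (5) and (5$'$), all contributions are nonpositive. ∎

Both conditions are verified for our polynomial in Section 5.

## 4. An isoperimetric inequality

This is the step that uses $\xi$.

**Lemma 3.** *We have*
$$\big(\mathbb E_M|\nabla u_{60}|^2\big)^{1/2}\ge\frac{n+120}{122}\,(125.9-\mu).$$

*Proof.* On the open future cone, define
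$$f(x)=\min_{w\in W}\big(-\langle x,w\xi\rangle\big).$$
Since $\xi$ lies in the closed chamber, $f(x)=-\langle x,w\xi\rangle$ on the cone over $wP$. Thus $f$ is positive, concave, homogeneous of degree one, and linear on each chamber. It is invariant under $W$ and under the stabilizer of $P$, hence under $\Gamma$.

Let $X=\nabla\log f$ on $\mathbb H^n$. Inside a chamber we have $\Delta f=nf$, and
$$|X|^2=1+\frac{\langle\xi,\xi\rangle}{f^2}\le1,\qquad \operatorname{div}X=n-|X|^2\ge n-1 .$$

Let $y$ lie on exactly one mirror, with unit normal $e$. By symmetry and concavity, there is a number $\kappa(y)\ge0$ such that
$$f(y+\tau e)=f(y)\big(1-\kappa(y)|\tau|\big)\quad\text{for small }\tau .$$
It is the outward normal component of $X$ in each of the two adjacent chambers. Apply the divergence theorem on $M$ cut along the mirrors. The cusps contribute nothing, since $X$ is bounded and their cross-sections have area tending to zero. We obtain
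$$2\mu\,\mathbb E_\Sigma\kappa\ge n-1. \tag{8}$$

Now take a generic point $x$ and any mirror $H$. Write $x=y\cosh r+e\sinh r$, with $y=y_H(x)$, $r=r_H(x)$, and $e$ a unit normal of $H$. The function
$$\varphi(\tau)=f(y\cosh r+\tau e),\qquad|\tau|<\cosh r,$$
is even and concave. Therefore
$$\varphi'(\sinh r)\le\varphi'(0+)=-\kappa(y)f(y),\qquad f(x)\le\varphi(0)=f(y)\cosh r .$$
Since $\nabla r_H=(e+x\sinh r)/\cosh r$ and $f$ is homogeneous, it follows that
$$-\langle X,\nabla r_H\rangle=-\frac{\varphi'(\sinh r)}{f(x)\cosh r}-\tanh r\ \ge\ \frac{\kappa(y)}{\cosh^2r}-\tanh r .$$

Multiply by $(n+120)N_{60}^{-1}\tanh r\,\cosh^{-n-120}r$ and sum over $H$. The left side becomes $\langle X,\nabla u_{60}\rangle$. We average using (1), (8) and the integrals
$$\int_{\mathbb R}\frac{|\tanh r|}{\cosh^{123}r}\,dr=\frac2{123},\qquad\int_{\mathbb R}\frac{\tanh^2r}{\cosh^{121}r}\,dr=\frac{N_{60}}{122}.$$
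This gives
$$\mathbb E_M\langle X,\nabla u_{60}\rangle\ge(n+120)\Big(\frac{n-1}{123\,N_{60}}-\frac{\mu}{122}\Big).$$
Since $N_{60}<0.2284$, we have $122\cdot29/(123N_{60})>125.9$. The lemma follows from $|X|\le1$ and the Cauchy–Schwarz inequality. ∎

## 5. The test polynomial

Define a linear operator $U$ on polynomials, and a polynomial $q$, by
$$Uz^j=\frac{j+15}{20}\Big((2j+2)z^{j+1}-(2j+1)z^j\Big),$$
$$q(t)=\big(t-\tfrac15\big)^2\big(t-\tfrac92\big)^2\big(t-\tfrac{23}2\big)^2(t-23)^2\,\big(9t^3+49t^2+134t+60\big).$$
Put
$$\boxed{\;p_0=10^{-6}\,q(U)z^4,\qquad p=p_0+45\,z^{27}(56z-55).\;}$$
This polynomial was found by approximately solving a linear program. We use it in every dimension $n\ge30$.

### 5.1. Numerical data

We need three evaluations. All the numbers below are rational. They follow from the definition of $p$ and the formula
$$\int_0^1z^j(1-z)^{a-1}dz=\frac{j!}{(a)_{j+1}}.$$
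The sums involve heavy cancellation, so they should be checked in exact arithmetic.

**(a)** $p(1)=161.546\ldots$

**(b)** Let $\beta_i=\int_0^1p(z)(1-z)^{i-1/2}dz$. With errors less than $0.001$:

| $i$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|---|---|
| $\beta_i$ | −0.0036 | 17.332 | 7.757 | −1.686 | −5.886 | −6.727 | −6.037 |

| $i$ | 7 | 8 | 9 | 10 | 11 | 12 | 13 |
|---|---|---|---|---|---|---|---|
| $\beta_i$ | −4.852 | −3.659 | −2.643 | −1.848 | −1.258 | −0.836 | −0.543 |

**(c)** With $B$ the beta function, define a polynomial $R$ of degree $11$ by
$$\int_0^1p_0(wy)(1-y)^{13}dy=-10^4\,B(5,14)\,w^4\,R(1-w).$$
With errors less than $0.01$ in the coefficients,
$$\begin{aligned}R(x)={}&1.86-4.14x-15.36x^2-0.11x^3+74.08x^4+199.21x^5+320.55x^6\\&+373.60x^7+331.19x^8+221.30x^9+103.62x^{10}+26.72x^{11}.\end{aligned}$$

### 5.2. The geometric conditions

**Lemma 4.** *The polynomial $p$ satisfies (5) and (5$'$) for every $n\ge30$.*

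*Proof.* Condition (5$'$) holds because $h_n(0)=\beta_0<0$ for every $n$. We prove (5) in four steps.

*Step 1: an auxiliary inequality.* On $[0,1]$, (c) gives
$$R(x)\ge1.8-4.2x-15.5x^2+74x^4+199x^5+320x^6 .$$
The sum of the last three terms is a convex function of $x^2$. Its tangent at $x^2=1/16$ shows that it is at least $20.7x^2-0.74$. Hence
$$R(x)\ge1.06-4.2x+5.2x^2>0.$$
For the other summand of $p$ and for $w\le1$, we have
$$\int_0^1y^{27}(56wy-55)(1-y)^{13}dy=B(28,14)\big(\tfrac{112}3w-55\big)<0.$$
Together these give
$$\int_0^wp(z)(w-z)^{13}dz\le0\qquad(0\le w\le1). \tag{9}$$

For $c,x>0$, Euler's integral for ${}_2F_1(\frac{29}2,\frac12;\frac{29}2;-x/c)=(1+x/c)^{-1/2}$ reads
$$x^{27/2}(c+x)^{-1/2}=\frac{c^{14}}{B(\frac12,14)}\int_0^x(x-v)^{13}\,v^{-1/2}(c+v)^{-29/2}\,dv .$$
Take $x=w-z$ and apply (9) with $w-v$ in place of $w$. We obtain
$$\int_0^wp(z)(w-z)^{27/2}(c+w-z)^{-1/2}dz\le0\qquad(0\le w\le1,\ c>0). \tag{10}$$

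*Step 2: $n=30$ and $T\ge1$.* Inequality (9) with $w=1$ says that $h_{30}(1)\le0$. For $T>1$, inequality (10) with $w=1/T$ and $c=1-w$ says that $h_{30}(T)\le0$.

*Step 3: $n=30$ and $T<1$.* Put $y=T/(1-T)$. Then $h_{30}(T)=(1-T)^{27/2}Q(y)$, where
$$Q(y)=\int_0^1p(z)(1-z)^{-1/2}\big(1+y(1-z)\big)^{27/2}dz .$$
For $y>0$, the derivative $Q^{(14)}(y)$ is a positive multiple of the integral in (10) with $w=1$ and $c=1/y$. So it is nonpositive. Put $Y=3y$. By Taylor's theorem and (b),
$$\begin{aligned}Q(y)&\le\sum_{i=0}^{13}\binom{27/2}{i}\beta_i\,y^i\\&\le78Y+73Y^2-20.1Y^3-61.6Y^4-44.6Y^5-18.9Y^6-5.4Y^7-1.1Y^8 .\end{aligned}$$
The positive coefficients sum to $151$ and the negative ones to $-151.7$. Hence $Q\le151$ for $Y\le1$, and $Q\le151Y^2(1-Y)$ for $Y\ge1$. In particular, $Q\le0$ for $Y\ge1$ and $Q<-2700$ for $Y\ge3$. The values $Y=1$ and $Y=3$ correspond to $T=1/4$ and $T=1/2$. This proves (5) for $n=30$.

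*Step 4: $n>30$.* Let $\omega$ be the probability measure on $(0,1)$ proportional to $\tau^{27/2}(1-\tau)^{(n-32)/2}d\tau$. For $x\ge0$, the beta integral gives
$$(1-x)_+^{(n-3)/2}=\int(1-x/\tau)_+^{27/2}\,d\omega(\tau).$$
Since $C$ is nonincreasing,
$$h_n(T)=\int h_{30}(T/\tau)\,d\omega\le C(T)\int(1-T/\tau)_+^{27/2}d\omega=C(T)(1-T)_+^{(n-3)/2}.\qquad∎$$

### 5.3. The spectral condition

We use the following form of Wilson's orthogonality theorem ([Wi]; see also [KLS, §9.1]). Let $a,b>0$. Suppose that one of the following holds:

- $c,d$ are complex conjugates with positive real part;
- $c,d$ are real, $d>0$, $c\neq0$, and $a+c$, $b+c$, $c+d$ are positive.

Then there is a probability measure in the variable $x^2$ for which
$$\int(a+ix)_j(a-ix)_j=\frac{(a+b)_j(a+c)_j(a+d)_j}{(a+b+c+d)_j}\qquad(j\ge0). \tag{11}$$
It is supported on $x^2\ge0$, together with the points $x^2=-(c+k)^2$, $0\le k<-c$, when $c<0$.

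This measure is the normalized orthogonality measure of the Wilson polynomials. By the Chu–Vandermonde identity, (11) is equivalent to the statement that the Wilson polynomials of positive degree have integral zero.

**Lemma 5.** *For every $n\ge30$, we have $\widehat p_0\ge0$ on $[0,\infty)$ and $\widehat p_0(0)>2.92$.*

*Proof.* Let $n=30$. By (2), the operator $U$ corresponds to multiplication by $\lambda/40$. Hence
$$\widehat p_0(\lambda)=10^{-6}\,q(\lambda/40)\,N_4\,\Pi_4(\lambda)\ge0 .$$
Also $\widehat p_0(0)=3.40006815\cdot35\pi/128>2.92$, and this value does not depend on $n$.

Now let $n>30$, and indicate the dimension by a superscript. Write $\lambda=s(n-1-s)$. Then $\lambda+K_i=(2i-1+s)(2i+n-2-s)$, so
$$N_j\Pi^{(n)}_j(\lambda)=\frac{\pi}{j!}\cdot\frac{\big(\frac{1+s}2\big)_j\big(\frac{n-s}2\big)_j}{(n/2)_j}.$$
With $a=31/4$ and $b=29/4$, the same formula in dimension $30$ becomes
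$$N_j\Pi_j^{(30)}\big(4(b^2+x^2)\big)=\frac\pi{j!}\cdot\frac{(a+ix)_j(a-ix)_j}{(15)_j}.$$

Given $\lambda>0$, choose $s$ with $0<s\le(n-1)/2$ or with $\operatorname{Re}s=(n-1)/2$. Put
$$c=\frac{1+s}2-a,\qquad d=\frac{n-s}2-a .$$
Then
$$a+b=15,\qquad b+c=\frac s2,\qquad c+d=\frac{n-30}2,\qquad a+b+c+d=\frac n2.$$
In the real case $d\ge c$, and otherwise $d=\bar c$. So Wilson's theorem applies unless $c=0$. On the support of the measure we have $b^2+x^2>0$, because $b+c>0$ in the real case. By (11),
$$\widehat p_0^{\,(n)}(\lambda)=\int\widehat p_0^{\,(30)}\big(4(b^2+x^2)\big)\ge0 .$$
The cases $\lambda=0$ and $c=0$ follow by continuity. ∎

## 6. Proof of Theorem 2

By (2),
$$\widehat p(\lambda)=\widehat p_0(\lambda)+\frac{45N_{27}}{n+54}\,\lambda\,\Pi_{27}(\lambda).$$
Lemmas 1, 2 and 4 give $p(1)\ge\int\widehat p\,d\sigma$. Lemma 5 and $\sigma(\{0\})=\mu$ give $\int\widehat p_0\,d\sigma\ge2.92\mu$. We bound the other term using (4) and Lemma 3, and obtain
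$$p(1)\ge2.92\,\mu+\frac{45N_{27}}{122^2}\cdot\frac{(n+120)^2}{n+54}\cdot\frac{(125.9-\mu)_+^2}{\mu}.$$
We have $N_{27}>0.339$, and $(n+120)^2/(n+54)\ge150^2/84$ for $n\ge30$. Therefore
$$p(1)\ge2.92\,\mu+0.274\,\frac{(125.9-\mu)_+^2}{\mu}.$$

For real $A$ and $\theta\ge0$ we have $A_+^2/\mu\ge2\theta A-\theta^2\mu$. Taking $A=125.9-\mu$ and $\theta=2.4$ gives
$$p(1)\ge0.274\cdot4.8\cdot125.9+(2.92-0.274\cdot10.56)\,\mu>165 .$$
This contradicts $p(1)<162$. Hence $n\le29$, which proves Theorems 2 and 1. ∎
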